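\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\pb}{\operatorname{pb}}
\newcommand{\ECH}{\operatorname{ECH}}

\begin{document}
\title{Poisson Bracket Invariants and the Thurston Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Positivity of the Poisson bracket invariants of Buhovsky, Entov and Polterovich forces Hamiltonian chords of bounded time-length between two given sets. It is usually deduced from a Floer-type invariant of the sets. We show that for configurations built from a closed contact three-manifold, smooth topology alone is enough. If two domains, or two Legendrian graphs, cannot be separated by a union of tori, then the associated invariant in the symplectization is positive. No filling is needed, and the contact structure may be overtwisted. This gives a complete criterion in dimension three: two disjoint domains are joined by a chord of every Reeb flow if and only if no union of tori separates them. In that case the time-length of the chord is bounded linearly in the $C^0$-size of the contact form. We give applications to continuous first integrals and to chords between Legendrian knots. The proof uses embedded contact homology and the detection of the Thurston norm by Floer theory.
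\end{abstract}

\tableofcontents

\section{Introduction}

Which pairs of sets must be joined by a trajectory, whatever the Hamiltonian? Entov and Polterovich \cite{EP17,EP22} formalized this question through the notion of interlinking. In this paper we answer it for domains and Reeb flows in dimension three, and we prove the corresponding interlinking for Hamiltonian flows in dimension four.

Let $(M,\omega)$ be a symplectic manifold, with Hamiltonian vector fields defined by $\omega(X_H,\cdot)=-dH$. A \emph{chord} from $X_0$ to $X_1$ is a segment of a trajectory which starts on $X_0$ and ends on $X_1$.

\begin{definition}[\cite{EP17}]
Let $X_0,X_1,Y_0,Y_1\subset M$ be compact sets with $X_0\cap X_1=Y_0\cap Y_1=\emptyset$, and let $\kappa>0$. The pair $(Y_0,Y_1)$ \emph{autonomously $\kappa$-interlinks} $(X_0,X_1)$ if each complete Hamiltonian $H\colon M\to\R$ with
\[
\Delta:=\min_{Y_1}H-\max_{Y_0}H>0
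\]
has a chord from $X_0$ to $X_1$ of time-length at most $\kappa/\Delta$.
\end{definition}

The basic configuration comes from a closed contact manifold $\Sigma$ with a contact form $\alpha$, and two disjoint compact sets $K_0,K_1\subset\Sigma$. Inside $([a,b]\times\Sigma,d(r\alpha))$ one takes
\begin{equation}\label{eqn:quadruple}
X_0=[a,b]\times K_0,\quad X_1=[a,b]\times K_1,\quad Y_0=\{a\}\times\Sigma,\quad Y_1=\{b\}\times\Sigma.
\end{equation}
For Legendrian $K_0,K_1$, Entov and Polterovich \cite{EP22} derive interlinking from a long bar in the barcode of Legendrian contact homology. Ganor \cite{Gan24} derives it from a long bar in wrapped Floer homology, when $\Sigma$ bounds a Liouville domain and the $K_i$ bound exact Lagrangians. Here we replace these hypotheses by a condition which does not involve the contact structure.

From now on $\Sigma$ is a closed connected oriented three-manifold. Contact structures are positive and cooriented, and contact forms respect the coorientation.

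\begin{definition}
Two disjoint nonempty compact sets $K_0,K_1\subset\Sigma$ are \emph{separated by tori} if there is a finite union of disjoint smoothly embedded tori in $\Sigma\setminus(K_0\cup K_1)$ which meets every path from $K_0$ to $K_1$.
\end{definition}

The tori may be compressible. Two disjoint handlebodies, obtained by shrinking the two halves of a Heegaard splitting of genus at least two, are not separated by tori. Neither are two domains whose exterior is irreducible and contains no incompressible torus, since then every torus in the exterior is null-homologous.

We work with two kinds of sets. A \emph{domain} is a compact codimension zero submanifold with smooth boundary. Next, let $R\subset(\Sigma,\xi)$ be a compact surface on which some contact form for $\xi$ restricts to the Liouville form of a Liouville domain. We call the core of this Liouville domain a \emph{Legendrian core}. Legendrian links are examples, and so are Legendrian graphs with standard vertices, for which $R$ is a ribbon of the graph. Neither kind of set is required to be connected.

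We first state the result on Reeb flows.

\begin{mainthm}\label{thm:reeb}
Let $\xi=\ker\alpha_0$ be a contact structure on $\Sigma$. Let $K_0,K_1\subset\Sigma$ be disjoint and nonempty, each a domain or a Legendrian core, and assume that they are not separated by tori. Then there is $\mu>0$ such that for every contact form $\alpha=f\alpha_0$, the Reeb flow of $\alpha$ has a chord from $K_0$ to $K_1$, and a chord from $K_1$ to $K_0$, of time-length at most $\mu\max f$.
\end{mainthm}

The topological hypothesis is exactly the right one.

\begin{mainthm}\label{thm:criterion}
For disjoint nonempty domains $K_0,K_1\subset\Sigma$ the following are equivalent:
\begin{enumerate}
\item The Reeb flow of every contact form on $\Sigma$ has a chord from $K_0$ to $K_1$.
\item $K_0$ and $K_1$ are not separated by tori.
\end{enumerate}
Moreover, if two connected domains in $S^3$ are separated by tori, then after a smooth isotopy of the pair there is a contact form for the standard contact structure with no chord between them.
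\end{mainthm}

Theorem \ref{thm:reeb} is a consequence of our main theorem, a lower bound on the Poisson bracket invariant $\pb^+$. The definition of $\pb^+$ is recalled in Section \ref{sec:pb}.

\begin{mainthm}\label{thm:main}
Let $\xi=\ker\alpha_0$ and $K_0,K_1$ be as in Theorem \ref{thm:reeb}. There is $\mu>0$ with the following property. Let $\alpha=f\alpha_0$ be a contact form, let $0<a<b$, and let $M$ be any symplectic four-manifold containing $([a,b]\times\Sigma,d(r\alpha))$. Then the quadruple \eqref{eqn:quadruple} satisfies
\[
\pb^+_M(X_0,X_1,Y_0,Y_1)\ge\frac1\kappa,\qquad\text{where }\ \kappa=\mu\,(b-a)\max f .
\]
In particular, $(Y_0,Y_1)$ autonomously $\kappa$-interlinks $(X_0,X_1)$.
\end{mainthm}

\begin{remark}
The bound has the same shape as \cite[Theorem 2]{Gan24}, where $\mu$ is the left endpoint of a bar and the ratio $b/a$ is limited by the right endpoint. Theorem \ref{thm:main} places no limit on $b/a$. It applies to overtwisted manifolds, which have no Liouville filling. Its hypothesis is unchanged if two domains are moved by an arbitrary diffeomorphism of $\Sigma$, or if the edges of two Legendrian graphs are stabilized.
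\end{remark}

\begin{remark}
The closest precedent for the method is the proof of the chord conjecture in dimension three by Hutchings and Taubes \cite{HT11,HT13}. They use a surgery to turn chords into closed orbits, and they detect these orbits by Seiberg--Witten theory. Their theorem gives a chord with both ends on a given Legendrian link, but it does not prescribe the components on which the ends lie. For uniform bounds on such self-chords in higher dimensions see \cite{BC26,She26}. Interlinking for nontrivial Lagrangian cobordisms is studied in \cite{EP26}, and for particular Legendrian skeleta in prequantization bundles in \cite{Ops25}. The idea of bounding Poisson brackets by integrating $dF\wedge dG$ over holomorphic curves comes from \cite{BEP12}.
\end{remark}

We record three consequences. The first says that the chords appear on almost every energy level.

\begin{corollary}\label{cor:levels}
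In the setting of Theorem \ref{thm:main}, let $H\colon M\to\R$ be a complete Hamiltonian with $h_0:=\max_{Y_0}H<h_1:=\min_{Y_1}H$. For $T>0$, the set of $c\in(h_0,h_1)$ such that $\{H=c\}$ contains no chord from $X_0$ to $X_1$ of time-length at most $T$ has measure at most $\kappa/T$.
\end{corollary}

By the Liouville--Arnold theorem, the regular levels of a smooth first integral of a three-dimensional Reeb flow are unions of tori. A continuous first integral may have very wild levels, but the tori persist.

\begin{corollary}\label{cor:integral}
Let $I\colon\Sigma\to\R$ be a continuous function which is invariant under a Reeb flow. For any two values $s<t$ of $I$, the sets $\{I\le s\}$ and $\{I\ge t\}$ are separated by tori.
\end{corollary}

Two knots are always separated by tori, so Theorem \ref{thm:reeb} does not apply to them directly. It does apply once the knots are enlarged along their own chords. Let $\Lambda_0,\Lambda_1$ be disjoint Legendrian knots, and let $\varphi^t$ be a Reeb flow. Consider a chord from $\Lambda_i$ to itself, of time-length $\tau>0$, which avoids $\Lambda_{1-i}$. Close it up by an arc in $\Lambda_i$ to obtain $g\in\pi_1(\Sigma\setminus\Lambda_{1-i})$, and let $h$ be the class of $\Lambda_i$. We call the chord \emph{essential} if $h$ and $ghg^{-1}$ do not commute. We call it \emph{regular} if $\Lambda_i$ and $\varphi^\tau(\Lambda_i)$ have distinct tangent lines at each of their common points.

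\begin{corollary}\label{cor:knots}
Assume that the exterior of $\Lambda_0\cup\Lambda_1$ is irreducible and that every incompressible torus in it is boundary parallel; for instance, the link may be hyperbolic. If each of the two knots has a regular essential chord, then there are chords from $\Lambda_0$ to $\Lambda_1$ and from $\Lambda_1$ to $\Lambda_0$.
\end{corollary}

\subsection{Structure of the Paper}
Sections \ref{sec:pb} and \ref{sec:norm} collect what we need about $\pb^+$ and the Thurston norm. In Section \ref{sec:ech} we use embedded contact homology to prove a Poisson bracket inequality in which one of the two functions is replaced by a closed one-form.

Section \ref{sec:mainproof} contains the proof of Theorem \ref{thm:main}. We discard the two sets and close up their exterior to a new contact manifold. A function which separates the sets then gives rise to a closed one-form whose dual class has positive Thurston norm. Section \ref{sec:reeb} proves Theorems \ref{thm:reeb} and \ref{thm:criterion} and the corollaries. Section \ref{sec:discussion} lists what remains open.

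\section{Poisson Bracket Invariant}\label{sec:pb}

Let $X_0,X_1,Y_0,Y_1\subset M$ be compact, with $X_0\cap X_1=Y_0\cap Y_1=\emptyset$. Following \cite{BEP12,EP17}, set
\[
\pb^+_M(X_0,X_1,Y_0,Y_1)=\inf\max_M\{F,G\}.
\]
The infimum runs over $F,G\in C_c^\infty(M)$ with $F|_{X_0}\le0$, $F|_{X_1}\ge1$, $G|_{Y_0}\le0$ and $G|_{Y_1}\ge1$. It does not change if we require that
\begin{equation}\label{eqn:constant}
F\equiv i\ \text{ near }X_i\qquad\text{and}\qquad G\equiv i\ \text{ near }Y_i,\qquad i=0,1.
\end{equation}
To see this, compose $F$ and $G$ with a function $u\colon\R\to[0,1]$ which equals $0$ near $(-\infty,0]$, equals $1$ near $[1,\infty)$, and satisfies $0\le u'\le1+\eps$. The number $\max\{F,G\}$ is nonnegative, and it grows at most by the factor $(1+\eps)^2$.

\begin{theorem}[{\cite[Theorem 1.11]{EP17}}]\label{thm:EP}
If $\pb^+_M(X_0,X_1,Y_0,Y_1)\ge1/\kappa>0$, then $(Y_0,Y_1)$ autonomously $\kappa$-interlinks $(X_0,X_1)$.\qed
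\end{theorem}

For one-forms $\theta_1,\theta_2$ on a symplectic four-manifold, define a function $P_\omega(\theta_1,\theta_2)$ by
\[
\theta_1\wedge\theta_2\wedge\omega=\tfrac12P_\omega(\theta_1,\theta_2)\,\omega\wedge\omega .
\]
Then $\{F,G\}=P_\omega(dG,e\,dF)$, where the sign $e\in\{\pm1\}$ depends only on the convention for the bracket. Our argument works for either sign.

We call an almost complex structure $J$ \emph{compatible} if $\omega(\cdot,J\cdot)$ is a Riemannian metric. The next lemma converts an upper bound on the bracket into an upper bound on complex lines.

\begin{lemma}\label{lem:J}
Let $(W,\omega)$ be a compact symplectic four-manifold, possibly with boundary. Let $k>0$, and assume that $P_\omega(\theta_1,\theta_2)<k$ on $W$. Then there is a compatible $J$ such that
\[
\theta_1\wedge\theta_2(v,Jv)\le k\,\omega(v,Jv)\qquad\text{for all }v\in TW.
\]
\end{lemma}
\begin{proof}
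Fix a Riemannian metric $g$ and put $g_\eps=\theta_1^2+\theta_2^2+\eps g$. Let $J$ be the compatible almost complex structure obtained from $g_\eps$ and $\omega$ by polar decomposition. Each tangent space has linear coordinates in which $J$ is standard and
\[
\omega=dx_1\wedge dy_1+dx_2\wedge dy_2,\qquad g_\eps=\nu_1(dx_1^2+dy_1^2)+\nu_2(dx_2^2+dy_2^2),
\]
with $\nu_1\ge\nu_2>0$. The product $\nu_1\nu_2$ is the ratio of the volume form of $g_\eps$ to $\omega^2/2$. Since $\theta_1^2+\theta_2^2$ has rank at most two, $\delta:=\max_W\sqrt{\nu_1\nu_2}$ tends to $0$ with $\eps$.

Write $\theta_i=\theta_i'+\theta_i''$ according to the two coordinate planes. In the Euclidean norm of these coordinates, $|\theta_i'|^2\le\nu_1$ and $|\theta_i''|^2\le\nu_2\le\delta$. Hence
\[
\theta_1\wedge\theta_2=\theta_1'\wedge\theta_2'+O(\delta)=p\,dx_1\wedge dy_1+O(\delta)
\]
for some $p\in\R$, with absolute implied constants. Wedging with $\omega$ gives $p=P_\omega(\theta_1,\theta_2)+O(\delta)$. Therefore
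\[
\theta_1\wedge\theta_2(v,Jv)\le\big(\max(P_\omega(\theta_1,\theta_2),0)+O(\delta)\big)\,\omega(v,Jv),
\]
and it remains to take $\eps$ small.
\end{proof}

\section{The Thurston Norm}\label{sec:norm}

Let $E$ be a compact oriented three-manifold and let $A\in H_2(E;\Z)$. The \emph{Thurston norm} \cite{Thu86} of $A$ is
\[
x_E(A)=\min\sum_j\max(0,-\chi(S_j)).
\]
The minimum is over closed oriented surfaces embedded in the interior of $E$ which represent $A$, and the $S_j$ are the components of the surface. Thus $x_E(A)=0$ exactly when $A$ is represented by disjoint spheres and tori.

Gabai \cite[Corollary 6.18]{Gab83} proved that the minimum is unchanged if one allows arbitrary continuous maps of closed oriented surfaces. Consequently, every continuous map $q\colon E'\to E$ between compact oriented three-manifolds satisfies
\begin{equation}\label{eqn:gabai}
x_E(q_*A)\le x_{E'}(A)\qquad\text{for all }A\in H_2(E';\Z).
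\end{equation}

Floer homology detects the Thurston norm, by the work of Kronheimer and Mrowka \cite[Section 41]{KM07} and of Ozsv\'ath and Szab\'o \cite{OS04b}. We use the version for Heegaard Floer homology with untwisted coefficients, which can be found in \cite{Ni14}.

\begin{theorem}[\cite{OS04b,Ni14}]\label{thm:detect}
Let $Z$ be a closed connected oriented irreducible three-manifold and let $A\in H_2(Z;\Z)$. There is a $\operatorname{Spin}^c$ structure $\s$ on $Z$ with $\langle c_1(\s),A\rangle=x_Z(A)$ and $\widehat{HF}(Z,\s)\otimes\mathbb Q\neq0$.\qed
\end{theorem}

We need the following consequence for manifolds which may be reducible.

\begin{lemma}\label{lem:spinc}
Let $Z$ be a closed connected oriented three-manifold, and assume $x_Z(A)>0$. Then there are $\operatorname{Spin}^c$ structures $\s_+,\s_-$ with
\[
\pm\langle c_1(\s_\pm),A\rangle>0\qquad\text{and}\qquad HF^+(-Z,\s_\pm;\Z/2)\ne0 .
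\]
\end{lemma}
\begin{proof}
Write $Z=Z_1\#\cdots\#Z_m$ with prime summands, and correspondingly $A=\sum A_j$. Surfaces in the summands can be taken disjoint from the balls used for the sum. So $\sum x_{Z_j}(A_j)\ge x_Z(A)>0$.

If $Z_j$ is irreducible, choose $\s_j$ by Theorem \ref{thm:detect}. Otherwise $Z_j=S^1\times S^2$, its norm vanishes, and we let $\s_j$ be the torsion structure, for which $\widehat{HF}\cong\Z^2$. The sum $\s_+=\#_j\s_j$ satisfies $\langle c_1(\s_+),A\rangle>0$.

The remaining steps use standard properties from \cite{OS04a}. The K\"unneth formula gives $\widehat{HF}(Z,\s_+;\Z/2)\ne0$, and duality gives the same for $-Z$. The long exact sequence relating $\widehat{HF}$ and $HF^+$ then gives $HF^+(-Z,\s_+;\Z/2)\ne0$. By conjugation symmetry we may take $\s_-$ to be the conjugate of $\s_+$.
\end{proof}

\section{Embedded Contact Homology}\label{sec:ech}

\subsection{Definitions and Properties}
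Let $(Z,\zeta)$ be a closed connected contact three-manifold, and let $\lambda$ be a nondegenerate contact form for $\zeta$. We use $\Z/2$ coefficients. The chain complex of embedded contact homology is generated by certain \emph{orbit sets} $\Theta$, that is, finite sets of closed Reeb orbits with positive multiplicities. An orbit set has a homology class $[\Theta]\in H_1(Z;\Z)$ and an action $\int_\Theta\lambda$.

The generators in a class $\Gamma$ span a subcomplex. Up to a canonical isomorphism, its homology $\ECH(Z,\zeta,\Gamma)$ is independent of $\lambda$. By \cite{Tau10} and \cite{KLT20}, or by \cite{CGH24},
\begin{equation}\label{eqn:ECHHF}
\ECH(Z,\zeta,\Gamma)\cong HF^+(-Z,\s_\zeta+\operatorname{PD}(\Gamma);\Z/2).
\end{equation}
Every $\operatorname{Spin}^c$ structure has the form $\s_\zeta+\operatorname{PD}(\Gamma)$, and its first Chern class is $c_1(\zeta)+2\operatorname{PD}(\Gamma)$.

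The generators of action less than $L$ also span a subcomplex. For a nonzero $\sigma\in\ECH(Z,\zeta,\Gamma)$, the \emph{spectral invariant} $c_\sigma(\lambda)$ is the infimum of those $L$ for which $\sigma$ is represented in this subcomplex. For nondegenerate forms defining $\zeta$ one has \cite{Hut11,CHR15}
\begin{equation}\label{eqn:spectral}
c_\sigma(t\lambda)=t\,c_\sigma(\lambda)\ \text{ for }t>0,\qquad c_\sigma(\lambda)\le c_\sigma(\lambda')\ \text{ if }\lambda<\lambda'.
\end{equation}
Here and below, an inequality between two forms defining the same contact structure refers to their ratio.

\subsection{Holomorphic Curves of Bounded Area}
Fix $0<a<b$, and let $W=[a,b]\times Z$ with $\omega=d(r\lambda)$. This is an exact cobordism from $(Z,b\lambda)$ to $(Z,a\lambda)$, with completion $(0,\infty)\times Z$. Choose generic cylindrical almost complex structures $J_+$ and $J_-$ which define the chain complexes of $b\lambda$ and $a\lambda$. Both are compatible with $\omega$. We call a compatible $J$ on $(0,\infty)\times Z$ \emph{admissible} if it equals $J_+$ for $r\ge b$ and $J_-$ for $r\le a$. No genericity is required in the interior of $W$.

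The following is the theorem of Hutchings and Taubes on cobordism maps, in the case of a product cobordism.

\begin{theorem}[{\cite[Theorem 1.9]{HT13}}]\label{thm:HT}
Let $J$ be admissible and let $L>0$. There is a chain map $\Phi^L$ from the subcomplex of action less than $L$ for $b\lambda$ to the corresponding subcomplex for $a\lambda$, with two properties.
\begin{enumerate}
\item It sends a cycle representing $\sigma\in\ECH(Z,\zeta,\Gamma)$ to a cycle representing $\sigma$.
\item If the coefficient of $\Theta_-$ in $\Phi^L\Theta_+$ is nonzero, then there is a broken $J$-holomorphic curve from $\Theta_+$ to $\Theta_-$.\qed
\end{enumerate}
\end{theorem}

A broken curve has one level in the completion of $W$. It also has finitely many levels above and below it, in the symplectizations of the two ends. The asymptotic orbit sets of consecutive levels agree. A level may be disconnected, and its components carry positive multiplicities.

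\begin{proposition}\label{prop:closedform}
Let $\sigma\in\ECH(Z,\zeta,\Gamma)$ be nonzero. Let $\eta$ be a closed one-form on $W$, and let $G\colon W\to\R$ be a smooth function which equals $0$ near $\{a\}\times Z$ and $1$ near $\{b\}\times Z$. If $k>0$ and $P_\omega(dG,\eta)<k$ on $W$, then
\[
\langle[\eta],\Gamma\rangle\le k\,(b-a)\,c_\sigma(\lambda).
\]
\end{proposition}
\begin{proof}
Lemma \ref{lem:J} gives a compatible $J$ on $W$ with
\begin{equation}\label{eqn:pointwise}
dG\wedge\eta(v,Jv)\le k\,\omega(v,Jv).
\end{equation}
Near $\partial W$ the form $dG\wedge\eta$ vanishes, so there \eqref{eqn:pointwise} holds for every compatible structure. The space of compatible structures is contractible. We may therefore modify $J$ near $\partial W$ and extend it to an admissible structure, keeping \eqref{eqn:pointwise}.

Write $c=c_\sigma(\lambda)$ and fix $L>bc$. By \eqref{eqn:spectral}, the class $\sigma$ is represented for $b\lambda$ by a cycle $z$ of action less than $L$. The cycle $\Phi^Lz$ represents $\sigma$ for $a\lambda$, so it contains a generator $\Theta_-$ of action at least $ac$. By Theorem \ref{thm:HT}, a broken curve joins some generator $\Theta_+$ of $z$ to $\Theta_-$.

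Let $C$ be the level of this broken curve in the completion of $W$, with asymptotic orbit sets $\Theta_+'$ and $\Theta_-'$. Along the other levels the homology class is preserved, and the action does not increase downwards. Thus
\[
[\Theta'_+]=\Gamma,\qquad\int_{\Theta_+'}b\lambda<L,\qquad\int_{\Theta_-'}a\lambda\ge ac .
\]
The form $d\lambda$ is nonnegative on the part of $C$ outside $W$. Hence Stokes' theorem gives
\[
\int_{C\cap W}\omega\le\int_{\Theta_+'}b\lambda-\int_{\Theta_-'}a\lambda\le L-ac .
\]

Next, choose regular values $a'<b'$ of $r|_C$ in $(a,b)$, such that $G=0$ for $r\le a'$ and $G=1$ for $r\ge b'$. The cycle $C\cap\{r=b'\}$ is homologous to $\Theta_+'$. Since $dG\wedge\eta=d(G\eta)$, we obtain
\[
\langle[\eta],\Gamma\rangle=\int_{C\cap\{r=b'\}}\eta=\int_{C\cap W}dG\wedge\eta\le k\int_{C\cap W}\omega\le k\,(L-ac).
\]
Now let $L$ decrease to $bc$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

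The theorem reduces to the case of two domains.

\begin{theorem}\label{thm:domains}
Theorem \ref{thm:main} holds when both $K_0$ and $K_1$ are domains.
\end{theorem}

The reduction uses the next lemma. It squeezes a fixed domain arbitrarily close to a Legendrian core, with a uniform upper bound on the conformal factor.

\begin{lemma}\label{lem:squeeze}
Let $K$ be a Legendrian core and let $V$ be a neighborhood of $K$. There are a domain $N$ with $K\subset N\subset V$ and a constant $C\ge1$ with the following property. For every neighborhood $U$ of $K$ there is a contactomorphism $\psi$, supported in $V$, such that
\[
\psi(N)\subset U\qquad\text{and}\qquad\psi^*\alpha_0\le C\alpha_0 .
\]
\end{lemma}

We begin by deducing the general case from these two statements.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take disjoint neighborhoods $V_i$ of the $K_i$. If $K_i$ is a Legendrian core, let $N_i$ be given by Lemma \ref{lem:squeeze}. If $K_i$ is a domain, put $N_i=K_i$; the conclusion of the lemma then holds with $\psi=\operatorname{id}$. Let $C$ be a constant which works for both sets. Since $N_i\supset K_i$, the domains $N_0,N_1$ are not separated by tori. Let $\mu_0$ be the constant which Theorem \ref{thm:domains} gives for them.

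Suppose that $F,G$ satisfy \eqref{eqn:constant} for the quadruple \eqref{eqn:quadruple}. Then $F\equiv i$ near $[a,b]\times U_i$, for some neighborhood $U_i$ of $K_i$. Choose a contactomorphism $\psi$ with $\psi(N_i)\subset U_i$ for $i=0,1$ and with $\psi^*\alpha_0\le C\alpha_0$.

The map $\operatorname{id}\times\psi$ embeds $([a,b]\times\Sigma,d(r\,\psi^*\alpha))$ symplectically in $M$. Under this embedding, $F$ and $G$ satisfy \eqref{eqn:constant} for the quadruple associated with $N_0,N_1$. Moreover $\psi^*\alpha\le(C\max f)\,\alpha_0$. Theorem \ref{thm:domains} yields
\[
\max_M\{F,G\}\ge\frac1{C\mu_0\,(b-a)\max f}.
\]
So the bound holds with $\mu=C\mu_0$. The statement on interlinking follows from Theorem \ref{thm:EP}.
\end{proof}

\subsection{Squeezing onto a Legendrian Core}
\begin{proof}[Proof of Lemma \ref{lem:squeeze}]
Let $K$ be the core of $(R,\beta|_R)$, where $\beta$ is a contact form for $\xi$. The ratio of $\beta$ and $\alpha_0$ is bounded above and below, so it suffices to prove the estimate for $\beta$.

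Let $(\widehat R,\theta)$ be the completion of $R$, with Liouville vector field $v_\theta$. The Reeb flow of $\beta$ identifies a neighborhood of $K$ in $\Sigma$ with a neighborhood of $K\times\{0\}$ in $\widehat R\times\R$, with $\beta=dz+\theta$. We work in this model. The vector field $v=z\partial_z+v_\theta$ satisfies
\[
\mathcal L_v\beta=\beta,\qquad\beta(v)=z .
\]
Denote its flow by $\phi^t$.

Let $N$ be a domain obtained by rounding the corners of $R\times[-1,1]$, keeping the boundary transverse to $v$. The sets $\phi^{-t}(N)$ shrink to $K$ as $t\to\infty$, and each trajectory of $v$ outside $K$ crosses $\partial N$ exactly once. After replacing $N$ by some $\phi^{-t}(N)$, we may assume that $\phi^1(N)$ lies in the part of the model which is identified with an open subset of $V$. Define $\rho$ on the complement of $K$ by $\rho(\phi^t(x))=t$ for $x\in\partial N$, and put $\rho=-\infty$ on $K$.

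Choose a smooth function $u\colon\R\to[0,1]$ which vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$. Let $w$ be the contact vector field with $\beta(w)=u(\rho)z$. It vanishes on $N$ and equals $v$ on $\{\rho\ge1\}$, so it is complete. In general $w-u(\rho)v$ is a multiple of the vector in $\xi$ which is $d\beta$-dual to $d\rho|_\xi$. That vector is annihilated by $d\rho$, and hence
\begin{equation}\label{eqn:rho}
d\rho(w)=u(\rho).
\end{equation}
Write $\mathcal L_w\beta=h\beta$. Then $h=0$ on $N$ and $h=1$ on $\{\rho\ge1\}$. Fix $\delta\in(0,1)$ such that $h\le1$ on $\{\rho\le\delta\}$.

Let $\chi^t$ be the flow of $w$, and set $\psi_t=\phi^{-t}\circ\chi^t$ for $t\ge0$. This map is the identity on $\{\rho\ge1\}$, so it defines a contactomorphism of $\Sigma$ supported in $V$. It sends $N$ onto $\phi^{-t}(N)$, which lies in $U$ for large $t$. Finally,
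\[
\psi_t^*\beta=\exp\Big(\int_0^t(h\circ\chi^s-1)\,ds\Big)\beta .
\]
The integrand is bounded, and it can be positive only while the trajectory lies in $\{\delta\le\rho\le1\}$. By \eqref{eqn:rho}, a trajectory spends time at most $1/\min_{[\delta,1]}u$ there. So the conformal factor is bounded above independently of $t$.
\end{proof}

\subsection{Closing Up the Exterior}
Let $K_0,K_1\subset\Sigma$ be disjoint nonempty domains which are not separated by tori. Set
\[
E=\Sigma\setminus\operatorname{int}(K_0\cup K_1),\qquad A=[\partial K_0]\in H_2(E;\Z).
\]

\begin{proposition}\label{prop:closure}
The contact manifold $(E,\xi)$ embeds in a closed connected contact three-manifold $(Z,\zeta)$ which has classes $\Gamma_+,\Gamma_-\in H_1(Z;\Z)$ with
\[
\pm\,\Gamma_\pm\cdot A\ge1\qquad\text{and}\qquad\ECH(Z,\zeta,\Gamma_\pm)\ne0 .
\]
\end{proposition}
\begin{proof}
\textbf{The norm in $E$.} We claim that $x_E(A)>0$. Otherwise $A$ is represented by disjoint spheres and tori. After adding a small trivial handle to each sphere, it is represented by tori alone. A path from $\operatorname{int}K_0$ to $\operatorname{int}K_1$ has intersection number $\pm1$ with $A$. So these tori meet every path from $K_0$ to $K_1$, contrary to the assumption.

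Let $E_1,\dots,E_m$ be the components of $E$, and write $A=\sum A_j$ accordingly. We may assume that $x_{E_1}(A_1)>0$.

\textbf{The manifold $Z$.} Let $DE_j$ be the double of $E_j$, that is, the union of $E_j$ and a mirror copy along the boundary. Put
\[
Z=DE_1\#\cdots\#DE_m,
\]
where the sums are performed along balls in the interiors of the mirror copies. Then $E\subset Z$. Collapsing the other summands and then folding $DE_1$ onto $E_1$ gives a map $q\colon Z\to E_1$ with $q_*A=A_1$. By \eqref{eqn:gabai}, $x_Z(A)>0$.

\textbf{The contact structure.} Trivialize $TZ$. The cooriented plane field $\xi|_E$ is then given by a map $E\to S^2$. Folding extends this map to the doubles. After a homotopy supported near the balls used for the sums, it takes one constant value on all these balls, and so it extends to $Z$.

Thus $Z$ carries a cooriented plane field which is a contact structure near $E$ and equals $\xi$ on $E$. A plane field which is a positive contact structure near a closed set is homotopic, relative to that set, to a positive contact structure; see \cite{Eli89} and \cite[Theorem 1.1]{BEM15}. This gives $\zeta$ with $\zeta|_E=\xi$.

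\textbf{The classes $\Gamma_\pm$.} The surface $\partial K_0$ lies in $E$ and bounds in $\Sigma$. Therefore
\[
\langle c_1(\zeta),A\rangle=\langle c_1(\xi),[\partial K_0]\rangle=0 .
\]
Take $\s_\pm$ from Lemma \ref{lem:spinc}, and write $\s_\pm=\s_\zeta+\operatorname{PD}(\Gamma_\pm)$. Then $2\,\Gamma_\pm\cdot A=\langle c_1(\s_\pm),A\rangle$, so $\pm\Gamma_\pm\cdot A$ is a positive integer. The groups $\ECH(Z,\zeta,\Gamma_\pm)$ are nonzero by \eqref{eqn:ECHHF}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:domains}}
\begin{proof}
\textbf{Choice of the constant.} Let $(Z,\zeta)$ and $\Gamma_\pm$ be as in Proposition \ref{prop:closure}, and pick nonzero classes $\sigma_\pm\in\ECH(Z,\zeta,\Gamma_\pm)$. Fix a nondegenerate contact form $\lambda_0$ for $\zeta$, scaled so that $\alpha_0<\lambda_0$ on $E$. Set
\[
\mu=\max\big(c_{\sigma_+}(\lambda_0),\,c_{\sigma_-}(\lambda_0)\big).
\]
This number is positive because $\Gamma_\pm\neq0$. It does not depend on $f$, $a$, $b$ or $M$.

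\textbf{Transfer to $Z$.} Let $\alpha=f\alpha_0$. Using a partition of unity, extend $\alpha|_E$ to a contact form $\lambda$ for $\zeta$ with
\begin{equation}\label{eqn:dominate}
\lambda<(\max f)\,\lambda_0 .
\end{equation}
Put $W=[a,b]\times Z$ and $\omega=d(r\lambda)$. The piece $[a,b]\times E$ is contained both in $M$ and in $W$, with the same symplectic form.

Let $F,G$ satisfy \eqref{eqn:constant}, and let $k>\max_M\{F,G\}$. Define a one-form $\eta$ on $W$ to be $e\,dF$ on $[a,b]\times E$ and zero elsewhere. Here $e$ is the sign from Section \ref{sec:pb}. The function $F$ is locally constant near $[a,b]\times\partial E$, so $\eta$ is smooth and closed.

Consider a loop in $\{b\}\times Z$ which is transverse to $\partial E$. Each of its arcs in $E$ contributes $e$ times the increment of $F$ to the integral of $\eta$. Since $F=0$ on $\partial K_0$ and $F=1$ on $\partial K_1$, the total is, up to a fixed sign, the intersection number of the loop with $\partial K_0$. Thus $[\eta]$ is Poincar\'e dual to $\pm A$. For one of the two pairs $(\Gamma,\sigma)=(\Gamma_\pm,\sigma_\pm)$ we therefore have
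\begin{equation}\label{eqn:pairing}
\langle[\eta],\Gamma\rangle\ge1 .
\end{equation}

Extend $G$ from $[a,b]\times E$ to a smooth function $G'$ on $W$ which equals $0$ near $\{a\}\times Z$ and $1$ near $\{b\}\times Z$. The function $P_\omega(dG',\eta)$ equals $\{F,G\}$ on $[a,b]\times E$ and vanishes elsewhere. Hence
\begin{equation}\label{eqn:strict}
P_\omega(dG',\eta)<k\quad\text{on }W.
\end{equation}

\textbf{The estimate.} The inequalities \eqref{eqn:dominate} and \eqref{eqn:strict} are strict. They persist when $\lambda$ is replaced by a $C^\infty$-close nondegenerate form for $\zeta$, and $\omega$ is changed accordingly. So we may assume that $\lambda$ is nondegenerate. By \eqref{eqn:pairing}, Proposition \ref{prop:closedform}, \eqref{eqn:spectral} and \eqref{eqn:dominate},
\[
1\le k\,(b-a)\,c_\sigma(\lambda)\le k\,\mu\,(b-a)\max f .
\]
Letting $k$ decrease to $\max_M\{F,G\}$ proves the bound on $\pb^+_M$. Interlinking follows from Theorem \ref{thm:EP}.
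\end{proof}

\section{Reeb Flows and the Proofs of Theorems \ref{thm:reeb} and \ref{thm:criterion}}\label{sec:reeb}

\subsection{Proof of Theorem \ref{thm:reeb}}
Apply Theorem \ref{thm:main} to $M=((0,\infty)\times\Sigma,d(r\alpha))$ with $a=1$ and $b=2$. The Hamiltonian $H=r$ generates the Reeb flow on each level, and it has $\Delta=1$. So there is a Reeb chord from $K_0$ to $K_1$ of time-length at most $\mu\max f$. The hypothesis is symmetric in $K_0$ and $K_1$. Exchanging them and taking the larger constant gives the second chord.\qed

\subsection{Proof of Theorem \ref{thm:criterion}}
Item 2 implies Item 1 by Theorem \ref{thm:reeb}.

Conversely, let $S$ be a union of tori which separates $K_0$ from $K_1$. Near each component of $S$, choose coordinates $(x,y,t)\in T^2\times(-\eps,\eps)$ in which the component is $\{t=0\}$ and the contact form
\[
\cos t\,dx+\sin t\,dy
\]
is positive. Its Reeb vector field is tangent to $S$.

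The kernel of this form contains the nowhere vanishing field $\partial_t$, so it has Euler number zero on each torus. In a trivialization of $T\Sigma$, the corresponding maps from the tori to $S^2$ therefore have degree zero, and they are null-homotopic. Hence the plane field extends over $\Sigma$. By \cite{Eli89,BEM15}, the germ of the contact structure along $S$ extends to a contact structure on $\Sigma$. The germ of the form extends to a form defining this structure. The resulting Reeb flow preserves $S$, and so it has no chord between $K_0$ and $K_1$.

Now let $K_0,K_1\subset S^3$ be connected. Every torus in $S^3$ separates, so the dual graph of $S$ is a tree, and a single component of $S$ separates $K_0$ from $K_1$. By Alexander's theorem it bounds a solid torus. A smooth isotopy takes this solid torus to a thin standard neighborhood of a transverse knot for the standard contact structure. There the structure is defined by $dz+\varrho^2d\vartheta$, where $z$ is the coordinate along the knot and $(\varrho,\vartheta)$ are polar coordinates. Extend this to a form for the standard structure on $S^3$. Its Reeb flow preserves the boundary of the solid torus, so it has no chord between the images of $K_0$ and $K_1$.\qed

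\subsection{Proofs of the Corollaries}
\begin{proof}[Proof of Corollary \ref{cor:levels}]
Denote the set in question by $O$. It is open, because $X_0$ and $X_1$ are compact. Suppose that its measure exceeds $\kappa/T$. Choose a smooth $u\colon\R\to\R$ with $0\le u'\le1$, with $u'$ supported in $O$, and with $u(h_1)-u(h_0)>\kappa/T$.

By Theorem \ref{thm:main}, the complete Hamiltonian $u\circ H$ has a chord from $X_0$ to $X_1$ of time-length less than $T$. This chord is nonconstant, so it lies on a level $\{H=c\}$ with $u'(c)>0$. Hence $c\in O$. As a chord of $H$ it also has time-length less than $T$, which contradicts the definition of $O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:integral}]
Choose domains with
\[
\{I\le s\}\subset K_0\subset\{I<\tfrac{s+t}2\},\qquad\{I\ge t\}\subset K_1\subset\{I>\tfrac{s+t}2\}.
\]
Since $I$ is invariant, no chord joins them. By Theorem \ref{thm:reeb} they are separated by tori, and the same tori separate the two smaller sets.
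\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
By symmetry it is enough to find a chord from $\Lambda_0$ to $\Lambda_1$. Suppose there is none. Let $\tau_0,\tau_1$ be the time-lengths of the given chords, and put
\[
K_0=\Lambda_0\cup\varphi^{\tau_0}(\Lambda_0),\qquad K_1=\Lambda_1\cup\varphi^{-\tau_1}(\Lambda_1).
\]
Both sets are connected. They are disjoint, and there is no chord from $K_0$ to $K_1$, since otherwise we would obtain a chord from $\Lambda_0$ to $\Lambda_1$.

Each $K_i$ is a Legendrian core. Indeed, by regularity the two knots forming $K_i$ meet in finitely many points. Near each such point there are Darboux coordinates $J^1\R$ in which one knot is the zero section and the other is the line $\{q=z=0\}$. By the Legendrian neighborhood theorem these charts extend along the edges. They identify a neighborhood of $K_i$ with a neighborhood of the core in the contactization of a plumbing of two copies of $T^*S^1$.

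By Theorem \ref{thm:reeb}, a union of tori $S$ separates $K_0$ from $K_1$. Consider the closure of the component of $\Sigma\setminus S$ which contains $K_0$. Its boundary is a union of components of $S$, and it has intersection number $\pm1$ with a path from $\Lambda_0$ to $\Lambda_1$. So one of these tori is homologically nontrivial in the exterior of the link. A compressible torus in an irreducible manifold is null-homologous. Hence this torus is incompressible, and therefore boundary parallel. It bounds a solid torus $V$ which contains one knot $\Lambda_i$ and avoids the other. Since $K_i$ is connected and misses $\partial V$, we have $K_i\subset V$.

It follows that the image of $\pi_1(K_i)$ in $\pi_1(\Sigma\setminus\Lambda_{1-i})$ is abelian. The flow gives a homotopy between the two knots forming $K_i$, and this homotopy avoids $\Lambda_{1-i}$ by our assumption. The given chord is the track of one point under the homotopy. So the image of $\pi_1(K_i)$ contains $h$ together with either $ghg^{-1}$ or $g^{-1}hg$. In both cases $h$ commutes with $ghg^{-1}$, which contradicts the assumption that the chord is essential.
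\end{proof}

\section{Discussion}\label{sec:discussion}
Three questions are left open by these results.

First, Theorem \ref{thm:criterion} is a criterion for all contact structures at once. For a fixed contact structure, a pair may be separated by tori and still be joined by chords of every Reeb flow. Two fibers in the cosphere bundle of a surface are an example, by \cite{Gan24}. We have not classified such pairs, even for Legendrian knots. It is natural to ask whether the only obstruction is separation by tori which are invariant under some Reeb flow of the given structure.

Second, Theorem \ref{thm:main} concerns autonomous Hamiltonians. Lemma \ref{lem:J} lets us absorb the two functions into the almost complex structure while the cobordism stays exact. For time-dependent Hamiltonians it seems necessary to deform the symplectic form itself, and Theorem \ref{thm:HT} does not cover the resulting cobordisms.

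Finally, Item 1 of Theorem \ref{thm:criterion} makes sense for all nowhere vanishing volume-preserving vector fields. Corollary \ref{cor:levels} gives chords on many hypersurfaces which need not be of contact type, but we do not know whether the criterion holds in that generality.

\end{document}
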